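\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sN}{\mathcal N}
\newcommand{\sR}{\mathcal R}
\newcommand{\Proof}{\noindent{\it Proof. }}
\newcommand{\QED}{\hfill Q.E.D.\medskip}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{rmk}[teo]{Remark}

\title{The Number of Moduli of Surfaces of Maximal Albanese Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In two notes of 1949 G. Castelnuovo took up the problem of bounding the number $M$ of moduli of an irregular surface. He asserted that $M\le p_g+2q$ if the surface has no irrational pencil.

Catanese [1984] disproved this by means of examples where $M$ grows like $4p_g$. He also proved that $M\le 10\chi+3K^2+108$ for every minimal surface of general type, and that $M\le p_g+3q-3$ if $q\ge 3$ and the wedge product of two 1-forms has a reduced irreducible divisor. Further bounds, under additional hypotheses, are due to Reider [1988], [2005] and to Catanese [1991]. Pirola and Zucconi [2003] established Castelnuovo's bound for surfaces whose Albanese map is birational onto its image.

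To our knowledge, the correct bound has remained unknown when the degree and the singularities of the Albanese map are arbitrary. We determine it here for all surfaces whose Albanese map is generically finite. This class contains every irregular surface without irrational pencils.

\medskip
{\bf Theorem \ref{main}.} {\it Let $S$ be a minimal complex surface of general type and of maximal Albanese dimension, and let $M(S)$ be the dimension of the moduli space at $[S]$. Then
$$M(S)\le 4\chi(\sO_S)+2 .$$
Equality holds exactly in the following cases:
\begin{itemize}
\item[(i)] the canonical model of $S$ is a double cover of an Abelian surface, branched on an ample divisor with at most negligible singularities;
\item[(ii)] $S$ is the symmetric square of a curve of genus $3$;
\item[(iii)] $S$ is a product of two curves of genus $2$.
\end{itemize}}
\medskip

In Castelnuovo's terms the bound reads $M\le 4p_g-4q+6$. It is attained for every value of $\chi$, and by Severi's inequality it implies $M\le K^2+2$.

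The proof follows the motion of the branch curves of the Albanese map. Clifford's theorem bounds the number of parameters of each curve by half the degree of its Gauss map, plus one. The difficulty is this last unit, since the number of curves is unbounded. We show that, from the second curve on, it disappears unless the curve is attached to the preceding ones at a point where two tangent directions meet. We call such a point a corner. Each corner contributes at least $3$ to $K^2+c_2=12\chi$, and this pays exactly for one parameter.

These two steps occupy Sections 2 and 3. The comparison between the zeros of a 1-form and the ramification divisor goes back to Severi [1932], and was developed by Catanese [1983] and Manetti [2003]. The idea of disregarding the torsion of the normal sheaf at a general point of a family is that of Arbarello and Cornalba [1981].

Section 4 lists the known results that we use. Sections 5, 6 and 7 treat the possible Albanese maps in turn, and Section 8 contains the main theorem and some examples.

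We do not settle the following questions.
\begin{itemize}
\item What is the sharp bound when the Albanese image is a curve? The coefficient of $\chi$ must be at least $7$ (Remark \ref{pencil}).
\item What is the sharp bound for $h^1(T_S)$? It can exceed $M(S)$, and our arguments only concern the reduced moduli space.
\item Which varieties of higher dimension have the most moduli?
\end{itemize}

\bigskip
\begin{center} NOTATION \end{center}
\medskip

\noindent
$S$ is a minimal surface of general type over $\mathbb C$, with canonical divisor $K$ and invariants $p_g,q,\chi,c_2$.\\
$a:S\to A$ is its Albanese map, and $Y=a(S)$ is assumed to be a surface. The degree of $a$ is that of $S\to Y$.\\
$V=H^0(\Omega^1_S)=H^0(\Omega^1_A)$, so that $T_A=V^*\otimes\sO_A$.\\
$S\stackrel{\pi}{\to}X\to A$ is the Stein factorization of $a$. A curve is {\it contracted} if its image in $X$ is a point.\\
$n_0$ is the number of zeros of a general $\alpha\in V$ at which $da$ is injective.

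\medskip\noindent
A {\it family} is a smooth projective family over a smooth irreducible variety $T$. It is {\it effective} if its map to the moduli space has finite fibres. We freely shrink $T$ and make generically finite base changes. Hence any construction on the geometric generic fibre (Albanese map, Stein factorization, components of a curve, normalization, blowing up) can be made simultaneously on all fibres, with constant numerical invariants.

\section{Ramification curves and corners}

A {\it ramification curve} is an irreducible curve $\Gamma\subset S$ which is not contracted and along which $da$ has generic rank one. Let $\tilde\Gamma$ be its normalization, and let
$$\tau_\Gamma\subset V^*\otimes\sO_{\tilde\Gamma}$$
be the saturation of the image of the differential of $\tilde\Gamma\to A$. Then $\tau_\Gamma^{-1}=\omega_{\tilde\Gamma}(-Z_\Gamma)$ is the subsheaf of $\omega_{\tilde\Gamma}$ generated by $V$, where $Z_\Gamma$ is the divisor of zeros of that differential. We put
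$$n_\Gamma=\deg\tau_\Gamma^{-1}\ge 0 .$$
Since $\Gamma$ is not rational, $K\cdot\Gamma>0$.

A {\it branch} at $p\in X$ is a point $z$ of some $\tilde\Gamma$ lying over $p$. Its {\it direction} is the fibre $\tau_z\subset V^*$ of $\tau_\Gamma$. We call $p$ a {\it corner} if it has two branches with distinct directions, and we write $\sigma$ for the number of corners.

If $da$ has rank one at $x\in\Gamma$, its image forms a line bundle on $\Gamma$ near $x$, which generically coincides with $\tau_\Gamma$. So every branch through $x$ has direction ${\rm im}(da_x)$. Therefore
\begin{equation}\label{rankzero}
\text{if $p$ is a corner and $\pi^{-1}(p)=\{x\}$, then $da_x=0$.}
\end{equation}

For a corner $p$ put $c_p=2$ if $\pi^{-1}(p)$ contains a $(-2)$-curve, and $c_p=1$ otherwise.

\begin{lem}\label{euler}
We have $c_2\ge n_0+\sum_\Gamma n_\Gamma+\sum_p c_p$, where the sums run over the ramification curves and the corners.
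\end{lem}

\Proof
Let $\alpha\in V$ be very general. It restricts to a nonzero form on each of the countably many nonzero Abelian subvarieties of $A$, and hence on each curve in $A$. So the divisorial part $\Delta$ of its zero scheme on $S$ consists of contracted curves. As a section of $\Omega^1_S(-\Delta)$, the form $\alpha$ has a finite zero scheme $W$, and
$$c_2=\sum_{p\in X}\big(\Delta_p\cdot(K-\Delta_p)+{\rm length}\,W_p\big),$$
where the index $p$ denotes the part over $p$. If $\Delta_p\ne0$, then $\Delta_p\cdot(K-\Delta_p)$ is positive because $\Delta_p^2<0$, and it is even by adjunction. So it is at least $2$, and all the summands are nonnegative.

By Bertini's theorem $\alpha$, as a section of $\tau_\Gamma^{-1}$, has $n_\Gamma$ distinct zeros, which avoid any prescribed finite set. At these points the image of $da$ is the fibre of $\tau_\Gamma$, so they are zeros of $\alpha$ on $S$. We thus find $n_0+\sum n_\Gamma$ distinct points of $W$, none of them over a corner.

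It remains to see that ${\rm length}\,W_p\ge c_p$ for a corner $p$ with $\Delta_p=0$. If $\pi^{-1}(p)$ is a point, use (\ref{rankzero}). Otherwise let $E_0$ be a component of $\pi^{-1}(p)$. Near this fibre $\alpha=du$, where $u$ is the pull back of a local linear function on $A$ vanishing at the image of $p$. Since $\Delta_p=0$, we have $\divi(u)=E_0+E'$ with $E_0\not\subset E'$, and $E'\cdot E_0=-E_0^2>0$. The form $du$ vanishes on $E_0\cap E'$, so $W_p\neq\emptyset$.

If $E_0$ is a $(-2)$-curve with local equation $y=0$, write $u=yw$. Then $du=w\,dy$ along $E_0$, so $W\cap E_0=E'\cap E_0$ has length $2$.
\QED

Take now general $\alpha,\beta\in V$. The canonical divisor $D=\divi(\alpha\wedge\beta)$ contains every ramification curve and every contracted curve. It is connected, being nef and big. Write
$$D=H+\sum_\Gamma m_\Gamma\Gamma+\sum_{p\in X}E_p ,$$
where $E_p$ is supported on $\pi^{-1}(p)$, and $H$ contains neither ramification curves nor contracted curves.

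We say that a corner $p$ {\it separates} if the ramification curves can be divided into two nonempty classes whose images in $X$ meet only at $p$.

\begin{prop}\label{noether}
Every ramification curve satisfies $K\cdot\Gamma\ge n_\Gamma/2$, and
\begin{equation}\label{basic}
12\chi\ \ge\ K\cdot H+n_0+\sum_\Gamma\Big(\frac{m_\Gamma+2}{2}\,n_\Gamma+\frac{H\cdot\Gamma}{2}\Big)+3\sigma .
\end{equation}
Suppose that $q=2$ and that $12\chi=\frac32\sum n_\Gamma+3\sigma$. Then no corner separates, and if $\sigma=0$ we have $K^2=4\chi$.
\end{prop}

\Proof
Put $\delta_\Gamma=p_a(\Gamma)-g(\tilde\Gamma)$. By adjunction $(K+\Gamma)\cdot\Gamma=n_\Gamma+\deg Z_\Gamma+2\delta_\Gamma$, whence
\begin{equation}\label{adj}
(m_\Gamma+1)K\cdot\Gamma=m_\Gamma(n_\Gamma+\deg Z_\Gamma+2\delta_\Gamma)+(D-m_\Gamma\Gamma)\cdot\Gamma .
\end{equation}
All the terms on the right are nonnegative, and the first assertion follows.

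The numbers
$$\sum_\Gamma(\deg Z_\Gamma+2\delta_\Gamma),\qquad \sum_\Gamma(D-H-m_\Gamma\Gamma)\cdot\Gamma$$
are sums of nonnegative local contributions. Let $u_p$ and $j_p$ be their respective parts over $p\in X$, and put $k_p=K\cdot E_p+(u_p+j_p)/2$. In $K^2=K\cdot D$ write $m_\Gamma=\frac{m_\Gamma-1}2+\frac{m_\Gamma+1}2$ and apply (\ref{adj}). This gives
\begin{equation}\label{ksquare}
K^2\ge K\cdot H+\frac12\sum_\Gamma\big((m_\Gamma-1)K\cdot\Gamma+m_\Gamma n_\Gamma+H\cdot\Gamma\big)+\sum_{p\ {\rm corner}}k_p .
\end{equation}

We claim that at every corner
\begin{equation}\label{three}
c_p+k_p\ge\max(3,\ 2+j_p/2).
\end{equation}
Choose two branches at $p$. Suppose first that $\pi^{-1}(p)$ is a point. By (\ref{rankzero}) both branches occur in the divisors $Z_\Gamma$, so $u_p\ge2$. If they belong to the same curve, this curve is singular at the point, and $u_p\ge4$. Otherwise $j_p\ge2$. Either way (\ref{three}) holds.

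Suppose next that $\pi^{-1}(p)$ is a curve. Both branches meet $E_p$, so $j_p\ge2$. Moreover $c_p+K\cdot E_p\ge2$, since $K$ has positive degree on every irreducible curve which is not a $(-2)$-curve. This proves the claim.

Inequality (\ref{basic}) now follows from Noether's formula, Lemma \ref{euler}, (\ref{ksquare}) and (\ref{three}).

Let finally $q=2$, so that $H=0$ and $n_0=0$, and assume the stated equality. Then Lemma \ref{euler} and (\ref{ksquare}) are equalities, all $m_\Gamma$ equal $1$, and $c_p+k_p=3$ at every corner. In particular $j_p\le2$. If $\sigma=0$ we obtain $c_2=\sum n_\Gamma=2K^2$, that is, $K^2=4\chi$.

Suppose that $p$ separates. For $i=1,2$ let $D_i$ be the sum of the curves of the $i$-th class and of the divisors $E_{p'}$, where $p'\ne p$ runs over the image of that class. Since $D$ is connected, $D=D_1+D_2+E_p$, and $D_i\cdot(D-D_i)>0$. These two numbers are even by adjunction, and they only involve intersections over $p$. Their sum is therefore at least $4$ and at most $j_p$, a contradiction.
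\QED

\section{Families of covers of a fixed surface}

Fix $Y\subset A$. By a {\it family of covers of $Y$} we mean a family of surfaces $S_t$, $t\in T$, with Albanese maps $a_t:S_t\to A$ of image $Y$, such that each $S_t$ is isomorphic over $A$ to only finitely many members. Let $S=S_t$ be a general member, with ramification curves $\Gamma_1,\dots,\Gamma_s$. We write $n_i,\tau_i$ for $n_{\Gamma_i},\tau_{\Gamma_i}$.

Given $\xi\in T_tT$, lift it locally to the total space of the curves $\tilde\Gamma_{i,t}$ and map the lift to $T_A$. Modulo $\tau_i$ the result does not depend on the lift. We obtain a section
$$\nu_i(\xi)\in H^0\big(\tilde\Gamma_i,(V^*\otimes\sO)/\tau_i\big).$$

\begin{lem}\label{inj}
If $\nu_i(\xi)=0$ for all $i$, then $\xi=0$.
\end{lem}

\Proof
Remove the reduced curves $a_t(\Gamma_{i,t})$ from the smooth locus of $Y$. By purity of the branch locus, $X_t\to Y$ is \'etale over the remaining open set. This set has only finitely many covers of a given degree, and the cover determines the minimal surface $S_t$ together with $a_t$. Hence the map
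$$T\to\Hilb(A)^s,\qquad t\mapsto (a_t(\Gamma_{i,t}))_i$$
has finite fibres, and its differential is injective at a general point.

The normal sheaf of a subvariety is torsion free, so a tangent vector to the Hilbert scheme is determined by its restriction to a dense open subset of the subvariety. On such a subset the $i$-th component of the image of $\xi$ is given by $\nu_i(\xi)$.
\QED

If $a_t(\Gamma_{i,t})$ is independent of $t$, then $\nu_i=0$. This applies when $a(\Gamma_i)$ lies in the singular locus of $Y$. For the other curves, the tangent planes of $Y$ extend to a rank two subbundle $\Theta_i\subset V^*\otimes\sO_{\tilde\Gamma_i}$, and $\nu_i(\xi)$ is a section of the line bundle
$$L_i=\Theta_i/\tau_i=\omega_{\tilde\Gamma_i}(-Z_{\Gamma_i})\otimes\det\Theta_i .$$
The bundle $\det\Theta_i^*$ is globally generated. Let $d_i$ be its degree. Then $L_i$ is special of degree $n_i-d_i$, and by Clifford's theorem
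\begin{equation}\label{cliff}
h^0(L_i)=0\qquad\text{or}\qquad h^0(L_i)\le\frac{n_i-d_i}2+1 .
\end{equation}

\begin{prop}\label{glue}
Let $Y$ be smooth and let $1\le r\le s$. Suppose that for each $i>r$ we have $d_i=0$, and that we are given a point
$$p_i\in\pi(\Gamma_i)\cap\pi(\Gamma_1\cup\dots\cup\Gamma_{i-1}).$$
Let $\sigma'$ be the number of distinct corners among the $p_i$. Then
$$\dim T\le\sum_{i\le r}h^0(L_i)+\sum_{i>r}\frac{n_i}2+\sigma'.$$
\end{prop}

\Proof
Consider the locus of the points of the surfaces $X_t$ which lie on the images of two distinct ramification curves. We may assume that this locus and its inverse images in the families $\tilde\Gamma_{i,t}$, with their reduced structures, are \'etale over $T$. Then $\xi\in T_tT$ lifts uniquely to this locus at each of its points $p$, and compatibly at every branch at $p$. Let $v_p(\xi)\in V^*$ be the image of the lift. By construction,
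\begin{equation}\label{velocity}
\nu_i(\xi)(z)=v_p(\xi)\ {\rm mod}\ \tau_z\quad\text{for every branch $z\in\tilde\Gamma_i$ at $p$.}
\end{equation}

Let $F_i\subset T_tT$ be the common kernel of $\nu_1,\dots,\nu_{i-1}$. Then $F_{s+1}=0$ by Lemma \ref{inj}, and $\nu_i$ embeds $F_i/F_{i+1}$ in $H^0(L_i)$.

For $i>r$ the bundle $L_i\cong\tau_i^{-1}$ is globally generated, with $h^0(L_i)\le n_i/2+1$. Choose a branch $z_i\in\tilde\Gamma_i$ at $p_i$. Call $i$ {\it exceptional} if all the branches of $\Gamma_1,\dots,\Gamma_{i-1}$ at $p_i$ have one and the same direction, different from $\tau_{z_i}$.

Let $\xi\in F_i$. By (\ref{velocity}), $v_{p_i}(\xi)$ lies in the direction of every branch of $\Gamma_1,\dots,\Gamma_{i-1}$ at $p_i$. If $i$ is not exceptional, then either two of these directions are distinct, so that $v_{p_i}(\xi)=0$, or they all equal $\tau_{z_i}$. In both cases $\nu_i(\xi)$ vanishes at $z_i$. Hence
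$$\dim F_i/F_{i+1}\le h^0(L_i)-1\le n_i/2 .$$

If $i$ is exceptional, then $p_i$ is a corner. The curves $\Gamma_1,\dots,\Gamma_i$ have two directions at $p_i$, so no later index with the same point is exceptional. Thus there are at most $\sigma'$ exceptional indices, and we conclude by summing over $i$.
\QED

\section{Generalities on irregular surfaces}

We shall use the following results.

\begin{itemize}
\item The Castelnuovo--Beauville inequality (Beauville [1982]): $p_g\ge2q-4$, with equality only if $S$ is the product of a curve of genus $2$ and a curve of genus $q-2$.
\item Debarre's inequality [1982]: $K^2\ge2p_g$ for a minimal irregular surface of general type.
\item Severi's inequality (Pardini [2005]): $K^2\ge4\chi$ in maximal Albanese dimension. Equality holds if and only if $q=2$ and the canonical model is a double cover of $A$ branched on an ample divisor with at most negligible singularities (Barja, Pardini and Stoppino [2016], Lu and Zuo [2019]).
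\item The classification for $p_g=q=3$ (Hacon and Pardini [2002], Pirola [2002]): either $K^2=6$ and $S$ is the symmetric square of a curve of genus $3$, or $K^2=8$ and $S=(C_2\times C_3)/(\mathbb Z/2)$. Here $C_g$ has genus $g$, and the involution is elliptic on $C_2$ and free on $C_3$. The surfaces of the second kind thus depend on $2+3=5$ moduli.
\item Ueno's theorem ([1975], Theorem 10.9): if $G\subset A$ is the identity component of the stabilizer of $Y$, then $Y/G$ is of general type. If $G=0$, the Gauss map of $Y$ is generically finite (Griffiths and Harris [1979], Section 4).
\end{itemize}

Maximal Albanese dimension means that $\bigwedge^4H^1(S,\mathbb C)\to H^4(S,\mathbb C)$ is nonzero, so it is preserved by deformation. Our task is therefore to bound the dimension of an effective family of such surfaces. From now on $S$ is a general member of such a family, and $M$ is the dimension of its base $T$.

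\section{The case of a birational Albanese map}

The first inequality below is Castelnuovo's bound for birational Albanese maps, for which see Pirola and Zucconi [2003]. We give a proof because we also need the other two assertions.

\begin{prop}\label{birational}
If $\deg a=1$, then
$$M\le p_g+2q-3\qquad\text{and}\qquad M\le\frac{n_0}2+2q-2 .$$
If $q=\chi+2\ge4$, the first inequality is strict.
\end{prop}

\Proof
Here $Y$ is of general type, so $q\ge3$ and $G=0$. Blow up $S$ to a surface $\hat S$ on which the Gauss map is a morphism, and let $\sE$ be the pull back of the universal rank two quotient bundle. The evaluation of 1-forms factors as
$$V\otimes\sO_{\hat S}\twoheadrightarrow\sE\hookrightarrow\Omega^1_{\hat S}.$$
The bundle $L=\det\sE\subset\omega_{\hat S}$ is globally generated and big. A general $\alpha\in V$, as a section of $\sE$, has simple zeros, which avoid any given proper closed subset. Hence $c_2(\sE)=n_0$.

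{\it Step 1.} Let $\kappa:T_tT\to H^1(T_{\hat S})\to H^1(\sE^*)$ be induced by the Kodaira--Spencer map. We claim that $\kappa$ is injective.

Let $T'$ be a general fibre of the map from $T$ to the moduli space of polarized Abelian varieties with level structure, and take $t$ general in $T'$. Suppose that $\kappa(\xi)=0$. The image of $\kappa(\xi)$ in $V^*\otimes H^1(\sO_{\hat S})=H^1(T_A)$ is the Kodaira--Spencer class of the Albanese varieties. So $\xi$ is tangent to $T'$, along which $A$ is constant.

Differentiating $a_t$ along $\xi$ gives a section of $(V^*\otimes\sO_{\hat S})/\sE^*$ with coboundary $\kappa(\xi)=0$. This section therefore comes from a vector $v\in V^*$. As in Lemma \ref{inj}, $(\xi,-v)$ is then killed by the differential of
$$T'\times A\to\Hilb(A),\qquad(t,x)\mapsto Y_t+x .$$
This map is $A$-equivariant and has finite fibres, so its differential at $(t,0)$ is injective. Thus $\xi=0$.

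{\it Step 2.} For general $\alpha,\beta\in V$, the curve $C\in|L|$ defined by $\alpha\wedge\beta$ is smooth and connected, of genus at least $2$. We have dual exact sequences
$$0\to\sO_{\hat S}^2\to\sE\to\sR\to0,\qquad 0\to\sE^*\to\sO_{\hat S}^2\to\sN\to0 .$$
Here $\sR$ and $\sN$ are line bundles on $C$, with $\sR\otimes\sN=L|_C$ and $\deg\sN=n_0$. Moreover $H^0(\sE^*)=0$, since $G=0$.

The image of $\kappa(\xi)$ in $H^1(\sO_{\hat S})^2$ is $(\xi\cdot\alpha,\xi\cdot\beta)$. The polarization identifies $H^1(\sO_{\hat S})$ with $V^*$, and $\langle\xi\cdot\alpha,\beta\rangle=\langle\xi\cdot\beta,\alpha\rangle$. So these images lie in a hyperplane, and the second sequence gives
\begin{equation}\label{polar}
M\le (h^0(\sN)-2)+(2q-1).
\end{equation}
By the first sequence, $H^0(\sR)$ contains $U=V/\langle\alpha,\beta\rangle\neq0$. Hence $\omega_C\otimes\sN^{-1}=\omega_{\hat S}|_C\otimes\sR$ is effective. Clifford's theorem gives $h^0(\sN)\le n_0/2+1$, which proves the second inequality.

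Multiplication by $\alpha\wedge\beta$ from $H^1(\sO_{\hat S})$ to $H^1(\omega_{\hat S})$ factors through $H^1(L)$. By Serre duality it is a skew form on $H^1(\sO_{\hat S})$. This form is nonzero on $(\bar\alpha,\bar\beta)$, so its rank is at least $2$. Thus $h^0(L|_C)\le(p_g-1)+(q-2)$. Hopf's lemma on products of sections on an integral curve now gives
\begin{equation}\label{hopf}
h^0(\sN)+(q-2)-1\le\dim\big(H^0(\sN)\cdot U\big)\le p_g+q-3 .
\end{equation}
So $h^0(\sN)\le p_g$, and (\ref{polar}) proves the first inequality.

{\it Step 3.} Suppose that $q=\chi+2\ge4$ and $M=p_g+2q-3$. Then $h^0(\sN)=p_g=2\chi+1$, and (\ref{hopf}) consists of equalities.

Requiring the sections of $U$ to vanish at a general point lowers $\dim U$ by one, and lowers the dimension of the product by at least one. Repeating this, we find a pencil $U_0\subset U$ with $\dim(H^0(\sN)\cdot U_0)\le h^0(\sN)+1$. Let $P$ be a general member of its moving part, of degree $k\le\deg\sR$. The base point free pencil trick gives $h^0(\sN(-P))\ge h^0(\sN)-1$. So the morphism $C\to\PP^{2\chi}$ defined by $|\sN|$ sends $P$ to a single point, whence $n_0\ge2\chi k$.

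We have $L^2\le K^2$, because $L$ is nef and $L\subset\omega_{\hat S}$. We also have $n_0\le c_2$ by Lemma \ref{euler}. Therefore
$$(4\chi+1)k\le2n_0+\deg\sR=n_0+L^2\le12\chi .$$
Thus $k\le2$, and $C$ is hyperelliptic.

Apply this to the curves of a general pencil $\alpha\wedge(\beta+\lambda\beta')=0$. Their hyperelliptic involutions define a birational involution $\iota$ of $S$ with rational quotient. The map $x\mapsto a(x)+a(\iota x)$ factors through this quotient, so it is constant. Hence $\iota$ acts as $-1$ on $V$, and $\alpha\wedge\beta$ descends to a nonzero holomorphic 2-form on a rational surface. This is absurd.
\QED

\section{Irregular surfaces with $q=2$}

\begin{prop}\label{qtwo}
If $q=2$, then $M\le4\chi+2$, and equality implies $K^2=4\chi$.
\end{prop}

\Proof
Here $Y=A$. Polarized Abelian surfaces have three moduli, so there is a subfamily of dimension at least $M-3$ on which $A$ is constant. Compose its Albanese maps with all the translations of $A$. Since surfaces of general type have finite automorphism groups, we obtain a family of covers of $A$ of dimension at least $M-1$.

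All the $d_i$ vanish. The curve $\bigcup\pi(\Gamma_i)=\pi(D)$ is connected, so we can order the ramification curves as in Proposition \ref{glue}, with $r=1$. Using (\ref{cliff}) and (\ref{basic}) we obtain
$$M-1\ \le\ 1+\sum_i\frac{n_i}2+\sigma'\ \le\ 1+\sum_i\frac{n_i}2+\sigma\ \le\ 4\chi+1 .$$

Suppose that $M=4\chi+2$. Then $\sigma'=\sigma$ for every admissible choice of the order and of the points $p_i$. Moreover the last part of Proposition \ref{noether} applies, so no corner separates.

If there were a corner $p$, we could therefore choose the order and the points with $p_i\neq p$ for all $i$. This would give $\sigma'<\sigma$. Hence $\sigma=0$, and $K^2=4\chi$ by the same proposition.
\QED

\section{Irregular surfaces with $q\ge3$ and Albanese map of degree at least $2$}

For $q\ge3$ the group $G$ is an elliptic curve or is trivial.

\begin{prop}\label{elliptic}
If $G$ is an elliptic curve, then $M\le4\chi+1$.
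\end{prop}

\Proof
Let $B$ be the normalization of the curve $Y/G$, and let $b\ge2$ be its genus. Since $Y/G$ generates $A/G$, we have $b\ge q-1$. Since not all 1-forms of $S$ come from $B$, we have $b=q-1$. The projection $A\to A/G$ is thus the composite of a surjection $A\to J(B)$ and an isogeny. Its kernel is connected, so the isogeny is an isomorphism. Hence $Y/G=B$, and $Y\to B$ is a smooth principal $G$-bundle.

Fix the isomorphism classes of $B$ and $G$. This leaves a subfamily of dimension at least $M-(3b-2)$. Along it $A$ is isogenous to $J(B)\times G$, so there are only countably many possibilities for the polarized variety $A$ and for the homomorphism $A\to J(B)$. They are therefore constant, and after a translation so is $Y$. Composing with the translations by $G$, we get a family of covers of $Y$ of dimension at least $M-3(b-1)$.

Let $F$ be a general fibre of $S\to B$, and put $l_i=F\cdot\Gamma_i$ and $m_i=m_{\Gamma_i}$. We may choose the basis $\alpha,\beta$ of a general pencil in $V$ so that $\beta\in H^0(\omega_B)$. Then $H$ is the pull back of the divisor of $\beta$ on $B$. Hence
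$$K\cdot H=(2b-2)K\cdot F,\qquad \sum_i m_il_i=K\cdot F\ge2,\qquad d_i=H\cdot\Gamma_i=2(b-1)l_i .$$
Moreover $n_i\ge d_i$, because for $l_i>0$ the sheaf $\tau_i^{-1}$ contains the pull back of $\omega_B$. It follows that
$$\frac{m_i-1}2\,n_i+\frac{H\cdot\Gamma_i}2\ge(b-1)m_il_i ,$$
and (\ref{basic}) gives
\begin{equation}\label{ellbound}
4\chi\ge2(b-1)+\sum_i\frac{n_i}2+\sigma .
\end{equation}

The curve $\pi(D)$ is connected, and $\pi(H)$ does not meet the images of the vertical curves $\Gamma_i$. So each connected component of $\bigcup\pi(\Gamma_i)$ contains the image of a horizontal curve. We may thus apply Proposition \ref{glue}, taking as $\Gamma_1,\dots,\Gamma_r$ the horizontal curves. By (\ref{cliff}),
$$M-3(b-1)\le\sum_i\frac{n_i}2+\sigma+\sum_{i\le r}\big(1-(b-1)l_i\big).$$
The last sum is nonempty, and each of its terms is at most $1-(b-1)\le0$. Together with (\ref{ellbound}) this yields $M\le4\chi+1$.
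\QED

\begin{prop}\label{gentype}
If $G=0$ and $\deg a\ge2$, then $M\le4\chi+1$.
\end{prop}

\Proof
Let $S'$ be the minimal model of $Y$, and put $n_0'=n_0(S')$. The surface $S'$ is of general type, and $S'\to Y\subset A$ is its Albanese map. Let $\mu$ be the dimension of the image of the family $S'_t$ in its moduli space. Proposition \ref{birational}, applied to an effective subfamily of dimension $\mu$, gives
\begin{equation}\label{mu}
\mu\le n_0'/2+2q-2 .
\end{equation}

Fixing $S'$, we obtain a family of covers of $Y$ of dimension $M-\mu$. Let $I$ be the set of indices $i$ for which $a_t(\Gamma_{i,t})$ moves in this family. For $i\in I$ and general $t$, this curve is neither contained in the singular locus of $Y$ nor contracted by the Gauss map. So $d_i>0$. As $\det\Theta_i^*$ is globally generated and $\tilde\Gamma_i$ is not rational, we even have $d_i\ge2$. Lemma \ref{inj} and (\ref{cliff}) now give
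\begin{equation}\label{moving}
M-\mu\le\sum_{i\in I}n_i/2 .
\end{equation}

Resolve $S\dashrightarrow S'$ to a morphism $\tilde S\to S'$, and let $P,Q$ be the pull backs of $K,K_{S'}$ to $\tilde S$. The ramification divisor of this morphism contains the strict transforms of the $\Gamma_i$, $i\in I$. Hence
$$K^2=P\cdot K_{\tilde S}\ge P\cdot Q+\sum_{i\in I}K\cdot\Gamma_i .$$
In particular $P^2\ge P\cdot Q$. The index theorem $(P\cdot Q)^2\ge P^2Q^2$ then gives $P\cdot Q\ge Q^2\ge2K_{S'}^2$. By the inequalities of Debarre and of Castelnuovo--Beauville, $K_{S'}^2\ge4(q-2)$.

On the other hand, the $n_0'$ zeros of a general form on $S'$ avoid any given proper closed subset, so $n_0\ge2n_0'$. Using $K\cdot\Gamma_i\ge n_i/2$ and Lemma \ref{euler}, and then (\ref{moving}) and (\ref{mu}), we find
\begin{align*}
12\chi=K^2+c_2&\ge8(q-2)+2n_0'+\frac32\sum_{i\in I}n_i\\
&\ge3M-6+2(q-2)+\frac{n_0'}2 .
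\end{align*}
Since $q\ge3$, it follows that $M<4\chi+2$.
\QED

\section{Surfaces with the maximal number of moduli}

\begin{teo}\label{main}
Let $S$ be a minimal complex surface of general type and of maximal Albanese dimension. Then $M(S)\le4\chi+2$. Equality holds exactly in the following cases:
\begin{itemize}
\item[(i)] the canonical model of $S$ is a double cover of an Abelian surface, branched on an ample divisor with at most negligible singularities;
\item[(ii)] $S$ is the symmetric square of a curve of genus $3$;
\item[(iii)] $S$ is a product of two curves of genus $2$.
\end{itemize}
\end{teo}

\Proof
Take an effective family dominating a component of the moduli space through $[S]$ of dimension $M=M(S)$. Its members have maximal Albanese dimension and the same $p_g,q,K^2$ as $S$.

Suppose that the Albanese map of the general member has degree at least $2$. By Propositions \ref{qtwo}, \ref{elliptic} and \ref{gentype} we have $M\le4\chi+2$, and equality forces $K^2=4\chi$. This is case (i).

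Suppose that the degree is $1$. The Castelnuovo--Beauville inequality says that $q\le\chi+3$. If $q=\chi+3$, all members are products of a curve of genus $2$ and a curve of genus $\chi+1$. Then $M=3\chi+3\le4\chi+2$, with equality only in case (iii). If $q\le\chi+2$, Proposition \ref{birational} gives
$$M\le p_g+2q-3=\chi+3q-4\le4\chi+2,$$
and $M=4\chi+2$ requires $q=\chi+2=3$. Then $p_g=q=3$ and $M=6$. So $K^2=6$, and we are in case (ii).

Conversely, the surfaces (ii) and (iii) have $\chi=1$ and six moduli. A surface as in (i) is given by a polarized Abelian surface $(A,L)$ with $h^0(L)=\chi$, and by a divisor in $|2L|$. The pair $(A,L)$ depends on three moduli, $\dim|2L|=4\chi-1$, and the condition on the singularities is open. The double cover is the Albanese map, so the surface determines these data up to finite ambiguity. Hence $M(S)\ge4\chi+2$.
\QED

\begin{rmk}
The coefficient $4$ cannot be lowered for any fixed $q$, even among surfaces without irrational pencils (cf. the examples of Catanese [1984]).
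\end{rmk}

For $q=2$ use case (i) with $A$ simple. For $q\ge3$ let $Y$ be a smooth complete intersection surface in a simple Abelian variety of dimension $q$, and let $L$ be ample on $Y$. The double cover $S_k$ of $Y$ branched on a smooth curve in $|2kL|$ has irregularity $q$, by Kodaira vanishing. Its Albanese variety is simple, so it has no irrational pencil. Since $S_k$ and $Y$ have finite automorphism groups,
$$M(S_k)\ge\dim|2kL|=2k^2L^2+O(k),\qquad\chi(\sO_{S_k})=\tfrac12k^2L^2+O(k).$$

\begin{rmk}\label{pencil}
The hypothesis on the Albanese dimension cannot be dropped.
\end{rmk}

Let $B$ be an elliptic curve, and let $L$ have bidegree $(3,k)$ on $\PP^1\times B$, with $k\ge1$. The double covers branched on smooth curves of $|2L|$ have $q=1$ and $\chi=2k$. We have $\dim|2L|=14k-1$, and the automorphisms preserving $L$ form a group of dimension $3$. So these surfaces have at least $7\chi-4$ moduli.

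\end{document}
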